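\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{cite,amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title{Small-time stabilization of the three-dimensional Navier--Stokes system by a stationary feedback force of fixed direction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper deals with a viscous incompressible fluid in a bounded three-dimensional container, controlled by a force which has a fixed direction and is supported in an arbitrary open set. The linearized system need not be null controllable, and only open-loop controls were known to bring the fluid to rest. We construct a continuous stationary feedback law which makes the rest state small-time stable and stops every Leray--Hopf solution in finite time. The overshoot is bounded by any prescribed power $\theta<1/2$ of the initial norm; in a ball no control can achieve $\theta>1/2$. The proof combines the return method, backstepping, and an implicit Lyapunov function.
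\end{abstract}

\section{Introduction}
We study the three-dimensional Navier--Stokes system with a localized control having two vanishing components. Its linearization at rest can have uncontrollable modes. Coron and Lissy \cite{CL} proved that the nonlinear system is nevertheless locally null controllable in small time. To the best of our knowledge, it has remained open whether a feedback law, even a time-varying one, can achieve this.

We give a positive answer in every smooth bounded domain and for every control region (Theorem~\ref{th-main}). The feedback law is stationary, continuous on the energy space, and smooth away from the origin. The construction has three ingredients: a line of controlled steady flows along which the convection term produces the missing forces, a backstepping step with homogeneous weights, and a Lyapunov function whose level sets are ellipsoids centered on this line.

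The plan is the following. Section~\ref{sec-model} presents the model and what is known about its controllability and stabilizability. In Section~\ref{sec-general} we define small-time stability and prove a stabilization theorem for a class of quadratic cascaded systems. Section~\ref{sec-NS} applies it to the fluid. Three inequalities are collected in the appendix.

\section{The model, its controllability and its stabilizability}\label{sec-model}
Let $\Omega\subset\R^3$ be a bounded connected open set with $C^\infty$ boundary and let $\omega\subset\Omega$ be a nonempty open set. After a rotation and a scaling, the force is parallel to $e_3=(0,0,1)$ and the viscosity is $1$:
\begin{equation}\label{NS}
y_t-\Delta y+(y\cdot\nabla)y+\nabla\pi=fe_3,\quad \dv y=0\ \text{ in }\Omega,\qquad y=0\ \text{ on }\partial\Omega .
\end{equation}
The control is the scalar function $f(t)\in L^2(\omega)$, extended by $0$.

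Let $H$ and $V$ be the closures of the divergence-free fields of $C_c^\infty(\Omega)^3$ in $L^2$ and in $H^1$. We write $\ip{\cdot}{\cdot}$ and $|\cdot|$ for the $L^2$ scalar product and norm, $P$ for the orthogonal projection onto $H$, and $A=-P\Delta$ for the Stokes operator, with domain $V\cap H^2$. Its eigenvalues are $0<\mu_1\le\mu_2\le\cdots$, with orthonormal eigenfunctions $w_j$.

A \emph{Leray--Hopf solution} is a weak solution $y\in C_w([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);V)$ of \eqref{NS} such that
\begin{equation}\label{energy}
|y(t)|^2+2\int_{t_0}^t|\nabla y|^2\le|y(t_0)|^2+2\int_{t_0}^t\ip{fe_3}{y},\quad\forall t\ge t_0,
\end{equation}
for $t_0=0$ and for almost every $t_0>0$. We call such a $t_0$ a \emph{good time}. A solution is \emph{strong} if it belongs to $H^1_{\rm loc}([0,\infty);H)\cap L^2_{\rm loc}([0,\infty);D(A))$.

\subsection{Controllability properties}
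With three control components, local exact controllability is classical \cite{FGIP}. One component can be removed, both for the Stokes system \cite{CG,CFS} and for the local null controllability of the Navier--Stokes system \cite{CaG}. When two components are removed, the Stokes system may fail to be even approximately controllable \cite{LZ}. Coron and Lissy \cite{CL} overcame this by the return method \cite{C92}. Their theorem has recently been made global by Huang, Liu and Zhuo \cite{HLZ} and by Liao, L\"u, Wang and Zhang \cite{LLWZ}. All these controls are open-loop.

\subsection{Stabilizability properties}
Exponential stabilization by interior feedback laws with vector-valued actuators is well understood. See \cite{BT} for local results and \cite{HHLZ} for semiglobal results with dynamic controllers.

Small-time stabilization of parabolic equations was obtained by Coron and Nguyen \cite{CN} for the one-dimensional heat equation, and by Xiang \cite{X} for the two-dimensional Navier--Stokes system with all control components. Their feedback laws are time-periodic and rest on the null controllability of the linearized system. For systems with an uncontrollable linearization, time-varying laws exploiting the quadratic terms give asymptotic stability in \cite{CR,CRX}.

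For \eqref{NS} the quadratic term has to be used, and this has a price.

\begin{proposition}\label{prop-ball}
Let $\Omega$ be the unit ball. There exists $\psi\in H$ with $|\psi|=1$ and the following property. For every $T>0$ there exists $c_T>0$ such that, for every $d>0$ and every control $f$, every Leray--Hopf solution with $y(0)=d\psi$ and $y(T)=0$ satisfies $\sup_{[0,T]}|y(t)|\ge c_T\sqrt d$.
\end{proposition}

\noindent\textbf{Proof.} Let $g$ be a radial function such that $gx_1$ is an eigenfunction of the Dirichlet Laplacian, with eigenvalue $\mu$. Let $\psi=g\,(-x_2,x_1,0)$, normalized in $L^2$. Then $\psi\in D(A)$, $A\psi=\mu\psi$ and $\psi_3=0$. Hence $\frac{d}{dt}\ip{y}{\psi}+\mu\ip{y}{\psi}=\ip{(y\cdot\nabla)\psi}{y}$, whatever $f$ is. Integrating gives $d\le Te^{\mu T}\|\nabla\psi\|_\infty\sup_{[0,T]}|y(t)|^2$. \hfill$\Box$

\section{Small-time stabilization}\label{sec-general}
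A stationary feedback law for \eqref{NS} is a bounded continuous map $U:H\to L^2(\omega)$ with $U(0)=0$. The closed-loop system is \eqref{NS} with $f(t)=U(y(t))$.

\begin{definition}
The origin is \emph{small-time stable} for the closed-loop system if, for all $T>0$ and $\epsilon>0$, there exists $d>0$ such that every Leray--Hopf solution with $|y(0)|\le d$ satisfies $|y(t)|\le\epsilon$ for $t\ge0$ and $y(t)=0$ for $t\ge T$.
\end{definition}

We shall obtain this property from a Lyapunov function which decreases at a constant speed. Its construction uses only the following structure.

\subsection{Small-time stabilization for quadratic cascaded systems}
In this subsection $H$ is any real Hilbert space and $A$ is a self-adjoint operator with compact resolvent and smallest eigenvalue $\mu_1>0$. Let $E_s$ be the span of the eigenvectors with eigenvalue at most $s^2$. Let $Z=D(A^{3/2})$, with $\|v\|_Z=|A^{3/2}v|$. Let $B:D(A)\times D(A)\to H$ be bilinear, with
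\begin{equation}\label{hypB}
\ip{B(u,v)}{v}=0\quad(u,v\in D(A)),\qquad |B(u,v)|\le C|u|\,\|v\|_Z\quad(u\in D(A),\ v\in Z).
\end{equation}
Let $\cU$ be a Hilbert space and let $S:\cU\to H$ be linear and bounded. We consider the control system
\begin{equation}\label{abstract}
\dot y=-Ay-B(y,y)+Sf .
\end{equation}

\begin{definition}
A vector of $H$ is \emph{actuated} if it lies in the range of $S$. A linear map from a Hilbert space $X$ to $H$ is \emph{actuated} if it equals $SN$ for some bounded linear map $N:X\to\cU$.
\end{definition}

\begin{theorem}\label{th-cascade}
Assume that there exist $Y\in Z$, a Hilbert space $X$, bounded linear maps $J,R:X\to Z$, and $K>1$ such that:
\begin{itemize}
\item[(H1)] the vectors $Y$, $AY$, $B(Y,Y)$ are actuated, and so are the maps $J$, $AJ$ and
\[\Gamma:\xi\mapsto B(Y,J\xi)+B(J\xi,Y)-R\xi;\]
\item[(H2)] the adjoints of $J,R:X\to H$ satisfy
\[|\psi|^2\le e^{(K-1)s}\left(|J^*\psi|^2+|R^*\psi|^2\right),\quad\forall s\ge1,\ \forall\psi\in E_s.\]
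\end{itemize}
Let $\theta\in(0,1/2)$ and $M>0$. Then there exist $c>0$ and continuous maps $U:H\to\cU$ and $\cV:\{|y|<1/2\}\to[0,\infty)$ with the following properties. Both vanish at $0$ and are $C^\infty$ away from $0$, $\cV$ is positive away from $0$, $\|U\|\le M$, and, for $0<|y|\le1/4$,
\begin{gather}
c\left(|y|+\|U(y)\|\right)\le e^{-1/\cV(y)}\le|y|^\theta,\label{sandwich}\\
\ip{\nabla\cV(y)}{-Ay-B(y,y)+SU(y)}\le-c\quad\text{if }y\in D(A).\label{decay}
\end{gather}
\end{theorem}

\begin{remark}
A model for (H1) is $\dot x_1=f_1$, $\dot x_2=f_2$, $\dot x_3=-x_1x_2$, where $Y$, $J$, $R$ correspond to the three axes. If $x_1$ is held near $a\ne0$, then $(x_3,x_2)$ is a double integrator with gain $a$. The amplitude $a$ must tend to $0$ with the state. Our level sets are therefore centered at $aY$, and are long enough in the direction of $Y$ to contain the origin.
\end{remark}

\begin{remark}
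Backstepping with homogeneous weights is a standard way to obtain small-time stability in finite dimension \cite{CP,ACP}. Lyapunov functions defined implicitly by a family of ellipsoids go back to Korobov \cite{K}; see also \cite{PEP}. The idea of turning a spectral inequality into a Lyapunov function, by giving a large weight to the low modes, is taken from Xiang \cite{X}.
\end{remark}

\noindent\textbf{Proof of Theorem~\ref{th-cascade}.}
Define $q>2$ by $(q-2)/(2q+4)=\theta$, and let $\lambda=K+1$. The level sets are indexed by $s\ge s_0$, where $s_0\ge1$ will be chosen large. The constants $C$ do not depend on $s_0$, $s$ or $y$. The constants $c_0,C_0>0$ may depend on $s_0$. A prime denotes $d/ds$.

\emph{Step 1: the ellipsoids.} Set
\begin{equation}\label{weights}
\varepsilon=e^{-\lambda s},\quad a=\varepsilon^q,\quad m=\varepsilon^{q+2},\quad\delta=\varepsilon^{2q+3},\qquad\text{so that}\quad\delta^2=am^3,\quad\delta e^{-Ks}=e^sm^2 .
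\end{equation}
Fix a convex $h\in C^\infty(\R)$ with $h=0$ on $(-\infty,0]$ and $h'=1$ on $[1,\infty)$. Let
\begin{equation}\label{defW}
W=\exp\left(-2Kh(s-A^{1/2})\right),\qquad\tau=\left(1-h'(s-s_0)\right)e^{-2q\lambda(s-s_0)} .
\end{equation}
The operator $W-I$ has its range in $E_s$. Locally in $s$ it involves finitely many modes, so $W$ is smooth in $s$ for the operator norm. Moreover
\[e^{-2Ks}I\le W\le I,\qquad-2KW\le W'\le0,\qquad\tau'\le-2q\lambda\tau\le 0,\]
with $\tau(s_0)=1$ and $\tau=0$ for $s\ge s_0+1$. Define
\begin{equation}\label{defG}
T=mJ+m^2R,\qquad G=\tau I+\delta^2W+TT^*+4a^2\ip{Y}{\cdot}Y .
\end{equation}
By \eqref{weights}, $G\ge(\tau+e^{2s}m^4)I$. We can therefore introduce the norm $\|v\|_s=\ip{G^{-1}v}{v}^{1/2}$ and the smooth function
\[Q(s,y)=\|y-aY\|_s^2 .\]

Taking $v=G^{-1}(aY)$ in the inequality $\ip{Gv}{v}\ge4\ip{aY}{v}^2$ gives $\|aY\|_s\le1/2$. By the triangle inequality,
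\begin{equation}\label{inner}
Q(s_0,y)<1\ \text{ if }|y|<1/2,\qquad Q(s,y)<1\ \text{ if }|y|\le m^2 .
\end{equation}
For $s\ge s_0+1$ one has $\|G\|\le Ca^2$. Hence
\begin{equation}\label{outer}
\left(s\ge s_0+1\text{ and }Q(s,y)\le1\right)\Rightarrow|y|\le Ca .
\end{equation}

\emph{Step 2: the Lyapunov function.} Let $(s,y)$ be such that $Q(s,y)=1$, and set
\[\varphi=G^{-1}(y-aY),\qquad\xi=T^*\varphi=mJ^*\varphi+m^2R^*\varphi,\qquad\eta=2a\ip{Y}{\varphi}.\]
Then
\begin{equation}\label{unit}
\tau|\varphi|^2+\delta^2\ip{W\varphi}{\varphi}+|\xi|^2+\eta^2=1 .
\end{equation}
In particular
\begin{equation}\label{size}
|\xi|\le1,\qquad|\eta|\le1,\qquad|\varphi|\le\frac{e^{Ks}}{\delta}=\frac{e^{-s}}{m^2},\qquad m|J^*\varphi|\le C .
\end{equation}
We have $\partial_sQ=-\ip{G'\varphi}{\varphi}-2a'\ip{Y}{\varphi}$ and $T'=-(q+2)\lambda(T+m^2R)$. Therefore
\[\partial_sQ=-\tau'|\varphi|^2+\delta^2\ip{(2(2q+3)\lambda W-W')\varphi}{\varphi}+2(q+2)\lambda\left(|\xi|^2+m^2\ip{R\xi}{\varphi}\right)+2q\lambda\eta^2+q\lambda\eta .\]
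By \eqref{unit} and \eqref{size}, this is at least $2q\lambda-Ce^{-s}-q\lambda$ and at most $C+|\tau'||\varphi|^2$. Since $\tau'=0$ for $s\ge s_0+1$, we get, for $s_0$ large,
\begin{equation}\label{transversal}
1\le\partial_sQ\le C_0\quad\text{whenever }Q=1 .
\end{equation}

Let $0<|y|<1/2$. By \eqref{inner} and \eqref{outer}, $Q(s_0,y)<1$ and $Q(s,y)>1$ for $s$ large. By \eqref{transversal}, the equation $Q(s,y)=1$ has exactly one root $s=s(y)>s_0$, and this root is a smooth function of $y$. From now on all quantities are evaluated at $s=s(y)$. We define
\[\cV(y)=\frac1{(q-2)\lambda s(y)},\qquad\cV(0)=0 .\]
Then
\begin{equation}\label{gradV}
e^{-1/\cV(y)}=\varepsilon^{q-2},\qquad\nabla\cV(y)=\frac{2\varphi}{(q-2)\lambda s^2\,\partial_sQ}.
\end{equation}
By \eqref{inner}, $|y|>m^2=\varepsilon^{2q+4}$. This gives the second inequality of \eqref{sandwich} and the continuity of $\cV$ at $0$. By \eqref{outer}, we also have $|y|\le C_0\varepsilon^{q-2}$.

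\emph{Step 3: the feedback law.} The identity $y=aY+G\varphi$ reads
\begin{equation}\label{split}
y=p+z,\qquad z=(\tau+\delta^2)\varphi+r,
\end{equation}
where
\[p=bY+mJ\xi,\qquad b=a(1+2\eta),\qquad r=\delta^2(W-I)\varphi+m^2R\xi .\]
Define
\begin{equation}\label{defF}
F(y)=Ap+b^2B(Y,Y)+bm\Gamma\xi+m^2J\left(aR^*\varphi-s^2J^*\varphi\right)+2a\left(2am\ip{R\xi}{\varphi}-s^2\eta\right)Y .
\end{equation}
By (H1), every term is actuated. Fix preimages under $S$ of the three vectors and factorizations of the three maps in (H1). This gives a smooth map $f$ on $\{0<|y|<1/2\}$ with $Sf=F$. By \eqref{size},
\[\|f(y)\|\le C\left(s^2a+a^2m|\varphi|\right)\le C\left(s^2a+a^2/m\right)\le C\varepsilon^{q-2}.\]
We set $U(0)=0$ and $U(y)=\chi(|y|^2)f(y)$, where $\chi:\R\to[0,1]$ is smooth, equal to $1$ on $[0,1/16]$ and to $0$ on $[1/9,\infty)$. Then \eqref{sandwich} holds, so $U$ is continuous at $0$. For $s_0$ large, $\|U\|\le M$.

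\emph{Step 4: the decay.} Let $y\in D(A)$ with $0<|y|\le1/4$. Since $p,r\in Z$, \eqref{split} shows that $\varphi\in D(A)$. We have
\[\ip{Ay}{\varphi}=\ip{Ap}{\varphi}+\tau\ip{A\varphi}{\varphi}+\delta^2\ip{AW\varphi}{\varphi}+m^2\ip{AR\xi}{\varphi}.\]
Since $\ip{B(y,\varphi)}{\varphi}=0$, we also have
\begin{gather*}
\ip{B(y,y)}{\varphi}=\ip{B(p,p)+B(z,p)+B(y,r)}{\varphi},\\
B(p,p)=b^2B(Y,Y)+bm(\Gamma\xi+R\xi)+m^2B(J\xi,J\xi).
\end{gather*}
The first three terms of \eqref{defF} cancel the actuated terms in these expressions. The last two, paired with $\varphi$ and added to $-bm\ip{R\xi}{\varphi}$, give
\begin{multline*}
-am\ip{\xi}{R^*\varphi}+am^2\ip{J^*\varphi}{R^*\varphi}-s^2m^2|J^*\varphi|^2-s^2\eta^2\\
=-am^3|R^*\varphi|^2-s^2m^2|J^*\varphi|^2-s^2\eta^2 .
\end{multline*}
As $am^3=\delta^2$, we obtain
\begin{equation}\label{identity}
\ip{-Ay-B(y,y)+F(y)}{\varphi}=-\cD-I_1-I_2-I_3,
\end{equation}
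with
\begin{gather*}
\cD=\tau\ip{A\varphi}{\varphi}+\delta^2\ip{AW\varphi}{\varphi}+\delta^2|R^*\varphi|^2+s^2m^2|J^*\varphi|^2+s^2\eta^2,\\
I_1=m^2\ip{AR\xi+B(J\xi,J\xi)}{\varphi},\qquad I_2=\ip{B(z,p)}{\varphi},\qquad I_3=\ip{B(y,r)}{\varphi}.
\end{gather*}

We first bound the remainders. From \eqref{unit} and \eqref{size},
\begin{gather*}
\|p\|_Z\le Ca,\qquad\|r\|_Z\le s^3\delta^2|\varphi|+Cm^2\le Cs^3\delta e^{Ks},\\
|z||\varphi|\le\tau|\varphi|^2+\delta^2|\varphi|^2+Cm^2|\varphi|\le Ce^{2Ks},\qquad|y||\varphi|\le Ca|\varphi|+|z||\varphi|\le C\frac{ae^{Ks}}{\delta}.
\end{gather*}
In the last inequality we used $\delta e^{Ks}\le a$. Since $q>2$, we have $ae^{2Ks}\le e^{-2s}$. Hence, by \eqref{hypB},
\begin{equation}\label{errors}
|I_1|+|I_2|+|I_3|\le Ce^{-s}+Cs^3ae^{2Ks}\le Ce^{-s}.
\end{equation}

We now bound $\cD$ from below. Lemma~\ref{lem-W}, which is where (H2) is used, gives
\[s^2\delta^2\ip{W\varphi}{\varphi}\le8\delta^2\ip{AW\varphi}{\varphi}+\delta^2|J^*\varphi|^2+\delta^2|R^*\varphi|^2 .\]
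By \eqref{size}, $|\xi|^2\le2m^2|J^*\varphi|^2+Ce^{-2s}$. Together with \eqref{unit} and $\delta\le m$, this yields
\[s^2\left(1-\tau|\varphi|^2\right)\le8\cD+Ce^{-s}.\]
If $\tau|\varphi|^2\le1/2$, we get $\cD\ge s^2/20$ for $s_0$ large. Otherwise $s<s_0+1$ and $\cD\ge\mu_1\tau|\varphi|^2\ge\mu_1/2$.

In both cases, for $s_0$ large, \eqref{errors} shows that the right-hand side of \eqref{identity} is at most $-\cD/2\le-c_0s^2$. Now \eqref{decay} follows from \eqref{transversal} and \eqref{gradV}. This ends the proof of Theorem~\ref{th-cascade}. \hfill$\Box$

\section{Small-time stabilization of the Navier--Stokes system}\label{sec-NS}
System \eqref{NS} has the form \eqref{abstract} with
\[B(u,v)=P((u\cdot\nabla)v),\qquad\cU=L^2(\omega),\qquad Sf=P(fe_3).\]
By the regularity of the Stokes problem, $Z\subset H^3(\Omega)^3\subset W^{1,\infty}(\Omega)^3$. Thus \eqref{hypB} holds.

Let us define $Y$, $J$ and $R$. For a compactly supported function $\Phi\in H^5(\omega)$, let
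\[u_\Phi=\curl\curl(\Phi e_3)=\nabla\partial_3\Phi-(\Delta\Phi)e_3 .\]
This field belongs to $Z$, and
\begin{equation}\label{poloidal}
u_\Phi=S(-\Delta\Phi),\qquad Au_\Phi=S(\Delta^2\Phi).
\end{equation}
Write $\Ball(x,\rho)$ for the open ball of center $x$ and radius $\rho$. After a translation, we may assume that $\overline{\Ball(0,16\rho)}\subset\omega$ for some $\rho>0$. Let $c_\pm=(\pm2\rho,0,0)$ and $O_\pm=\Ball(c_\pm,\rho)$. With $\sigma=x_1^2+x_2^2$, set
\begin{equation}\label{defPsi}
\Psi(x)=-\frac1{96}\,\zeta(\sigma+x_3^2)\left(8x_3^4-24x_3^2\sigma+3\sigma^2\right),
\end{equation}
where $\zeta\in C^\infty(\R)$ equals $1$ on $(-\infty,2\rho^2]$ and $0$ on $[3\rho^2,\infty)$. We take
\begin{gather}
Y=u_{\Psi(\cdot-c_+)}+u_{\Psi(\cdot-c_-)},\qquad X=H_0^5(O_+)\times H_0^5(O_-),\label{defY}\\
J(\Phi_+,\Phi_-)=u_{\Phi_++\Phi_-},\qquad R(\Phi_+,\Phi_-)=\curl\curl\big(\Phi_+\,(x-c_+)+\Phi_-\,(x-c_-)\big).\label{defJR}
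\end{gather}
The maps $J$ and $R$ are bounded from $X$ to $Z$.

\begin{remark}
Compactly supported axisymmetric flows without swirl are the reference trajectories of \cite{CL}. Here $Y$ is a steady pair of such flows. With a single axis, (H2) would fail in a ball centered on that axis, because $J^*$ and $R^*$ would vanish on the field $\psi$ of Proposition~\ref{prop-ball}. Modulo gradients, $R$ produces forces of the form $-(x-c)\Delta\Phi$. Such forces, with a moving center $c$, are used in \cite{LC} for the open-loop control of the Stokes system.
\end{remark}

\begin{proposition}\label{prop-structure}
The data \eqref{defY}--\eqref{defJR} satisfy (H1), and they satisfy (H2) for some $K>1$.
\end{proposition}

\noindent\textbf{Proof.} \emph{Property (H1).} By \eqref{poloidal}, $Y$, $AY$, $J$ and $AJ$ are actuated. The two flows in \eqref{defY} have disjoint supports. We may therefore treat them separately, placing the center at $0$.

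Write $F_1\simeq F_2$ if $F_1-F_2$ is the gradient of a compactly supported $H^1$ function; then $PF_1=PF_2$. We use the identities
\begin{gather*}
(u\cdot\nabla)v+(v\cdot\nabla)u\simeq\curl u\times v+\curl v\times u,\\
\curl u_\Phi\times v=(e_3\times\nabla\Delta\Phi)\times v=v_3\nabla\Delta\Phi-(v\cdot\nabla\Delta\Phi)e_3 .
\end{gather*}

The functions $w=(u_\Psi)_3$ and $g=\Delta\Psi$ are smooth functions of $(\sigma,x_3)$, vanishing for $\sigma+x_3^2\ge3\rho^2$. The same is true of
\[\Pi(\sigma,x_3)=-\int_\sigma^\infty(w\,\partial_\sigma g)(\sigma',x_3)\,d\sigma' .\]
The fields $\nabla\Pi$ and $w\nabla g$ have the same first two components. Hence
\[(u_\Psi\cdot\nabla)u_\Psi\simeq\left(w\,\partial_3g-\partial_3\Pi-u_\Psi\cdot\nabla g\right)e_3,\]
and $B(Y,Y)$ is actuated.

On $\Ball(0,\rho)$, a direct computation gives $\Delta\Psi=0$ and $w=\sigma/2-x_3^2$. Thus $\curl u_\Psi=0$ and $\nabla w=x-3x_3e_3$ on this ball. For $\Phi\in H^5_0(\Ball(0,\rho))$ we have
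\[w\nabla\Delta\Phi\simeq-(\Delta\Phi)(x-3x_3e_3),\qquad-(\Delta\Phi)x=-\Delta(\Phi x)+2\nabla\Phi\simeq\curl\curl(\Phi x).\]
It follows that
\[(u_\Psi\cdot\nabla)u_\Phi+(u_\Phi\cdot\nabla)u_\Psi\simeq\curl\curl(\Phi x)+\left(3x_3\Delta\Phi-u_\Psi\cdot\nabla\Delta\Phi\right)e_3 .\]
The last coefficient is a bounded linear function of $\Phi$ with values in $L^2(\omega)$. So $\Gamma$ is actuated.

\emph{Property (H2).} Let $s\ge1$, $\psi=\sum_{\mu_j\le s^2}a_jw_j$, and $N=(|J^*\psi|^2+|R^*\psi|^2)^{1/2}$. Set
\[g_0=\Delta\psi_3,\qquad g_\pm=(x-c_\pm)\cdot\Delta\psi .\]
Integrating by parts in \eqref{defJR}, and using $\curl\curl\psi=-\Delta\psi$, we get
\begin{equation}\label{weakobs}
\|g_0\|_{H^{-5}(O_+)}\le N,\qquad\|g_\pm\|_{H^{-5}(O_\pm)}\le N .
\end{equation}

The pressure associated with $w_j$ is harmonic, so $(\Delta+\mu_j)\Delta w_j=0$. Hence the function
\[(t,x)\mapsto\sum_{\mu_j\le s^2}a_j\cosh(t\sqrt{\mu_j})\,\Delta w_j(x)\]
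is harmonic on $\R\times\Omega$. Its $L^2$ norm on $(-1,1)\times\Omega$ is at most $Cs^2e^s|\psi|$. By the interior estimates for harmonic functions, each $g\in\{g_0,g_+,g_-\}$ satisfies
\begin{equation}\label{analytic}
\sup_{\Ball(0,16\rho)}|\partial^\alpha g|\le M_1C^{|\alpha|}|\alpha|!\quad\forall\alpha\in\mathbb N^3,\qquad M_1=Ce^{2s}|\psi| .
\end{equation}

Let $O$ be the ball attached to $g$ in \eqref{weakobs}, and let $O'$ be the concentric ball of half radius. Let $\phi\in C_c^\infty(O)$ be nonnegative and equal to $1$ on $O'$. Then
\[\|g\|_{L^2(O')}^2\le\|g\|_{H^{-5}(O)}\|\phi g\|_{H^5}\le CNM_1 .\]
By Lemma~\ref{lem-prop}, there exists $\nu\in(0,1)$, independent of $s$ and $\psi$, such that the three functions are bounded on $\Ball(0,8\rho)$ by $CN^\nu M_1^{1-\nu}$. Since $g_--g_+=4\rho\,\Delta\psi_1$, the same bound holds for $\Delta\psi_1$ and $\Delta\psi_3$. Lemma~\ref{lem-spec} then gives $|\psi|\le e^{Cs}N^\nu|\psi|^{1-\nu}$, which is (H2). \hfill$\Box$

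We can now prove our main result.

\begin{theorem}\label{th-main}
Let $\theta\in(0,1/2)$ and $M>0$. There exist $C>0$, $d_0\in(0,1)$, and a stationary feedback law $U:H\to L^2(\omega)$, of class $C^\infty$ on $H\setminus\{0\}$, with
\[\|U(y)\|\le\min\{M,C|y|^\theta\},\]
such that the following holds. For every $y_0\in H$, the closed-loop system has a Leray--Hopf solution with $y(0)=y_0$, and every such solution has these properties.
\begin{itemize}
\item[(i)] $y(t)=0$ for $t\ge C\log(2+|y_0|)$.
\item[(ii)] If $|y_0|\le d$ and $0<d\le d_0$, then
\[|y(t)|+\|U(y(t))\|\le Cd^\theta\quad\forall t\ge0,\qquad y(t)=0\quad\forall t\ge\frac C{\log(1/d)} .\]
\item[(iii)] If $y_0\in V$ and $|\nabla y_0|\le d_0$, the solution is strong and unique.
\end{itemize}
In particular, the origin is small-time stable for the closed-loop system.
\end{theorem}

\begin{remark}
By Proposition~\ref{prop-ball}, when $\Omega$ is a ball, (ii) cannot hold with $\theta>1/2$ for any choice of controls, open-loop or closed-loop.
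\end{remark}

\noindent\textbf{Proof.} We recall two classical facts \cite{T,S}. First, there exists $\kappa>0$ such that, if $|\nabla y(0)|\le\kappa$ and $\|f\|_{L^\infty(0,\infty;L^2)}\le\kappa$, then \eqref{NS} has a global strong solution, and $|y(t)|\le1/4$ for all $t$. This comes from the estimate
\[\tfrac d{dt}|\nabla y|^2+\mu_1|\nabla y|^2\le C|\nabla y|^6+C\|f\|^2 .\]
Second, every Leray--Hopf solution with the same initial value and the same force coincides with this strong solution.

Decreasing $M$, we may assume that $M\le\kappa$ and $M^2\le\mu_1\kappa^2/4$. Let $U$ and $\cV$ be given by Theorem~\ref{th-cascade} and Proposition~\ref{prop-structure}. The bound on $U$ follows from \eqref{sandwich} and $\|U\|\le M$.

\emph{Existence.} The Galerkin approximations $y_n$ of the closed-loop system exist for all times, since $U$ is continuous and bounded. The usual compactness argument gives a subsequence which converges in $L^2_{\rm loc}([0,\infty);H)$, and in $H$ for almost every $t$. By dominated convergence, $U(y_n)\to U(y)$ in $L^2_{\rm loc}([0,\infty);L^2(\omega))$. The limit $y$ is therefore a Leray--Hopf solution of the closed-loop system.

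\emph{Extinction.} Let $y$ be any Leray--Hopf solution of the closed-loop system. Suppose that $t_1$ is a good time with $|\nabla y(t_1)|\le\kappa$. We apply the two facts above to the force $f(t)=U(y(t))$. They show that $y$ is strong on $[t_1,\infty)$ and that $|y|\le1/4$ there.

The function $t\mapsto\cV(y(t))$ is continuous on $[t_1,\infty)$. On the open set where it is positive, it is locally absolutely continuous, with derivative at most $-c$ by \eqref{decay}. Hence
\begin{equation}\label{extinction}
\cV(y(t))\le\max\left\{0,\ \cV(y(t_1))-c(t-t_1)\right\},\quad\forall t\ge t_1 .
\end{equation}

It remains to find such a time $t_1$. Since $2\ip{fe_3}{y}\le|\nabla y|^2+M^2/\mu_1$, \eqref{energy} gives, for every good time $t_0$,
\begin{equation}\label{energy2}
|y(t)|^2+\int_{t_0}^t|\nabla y|^2\le|y(t_0)|^2+\frac{\kappa^2}4(t-t_0),\quad\forall t\ge t_0 .
\end{equation}
Thus, for every $\ell>0$, there is a good time $t\in(t_0,t_0+\ell)$ such that
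\begin{equation}\label{goodtime}
|\nabla y(t)|^2\le\frac{|y(t_0)|^2}{\ell}+\frac{\kappa^2}4 .
\end{equation}

\emph{Proof of (i).} Apply \eqref{goodtime} $j$ times with $\ell=2/\mu_1$, starting from $t_0=0$, and use $\mu_1|y|^2\le|\nabla y|^2$. We obtain a good time $t\le2j/\mu_1$ with
\[|\nabla y(t)|^2\le2^{-j}\mu_1|y_0|^2+\kappa^2/2 .\]
So one can take $t_1\le C\log(2+|y_0|)$. By \eqref{sandwich}, $\cV\le1/(\theta\log4)$ on $\{|y|\le1/4\}$. Now (i) follows from \eqref{extinction}.

\emph{Proof of (ii).} Apply \eqref{goodtime} with $t_0=0$ and $\ell=4d^2/\kappa^2$. We get a suitable time $t_1\le4d^2/\kappa^2$. By \eqref{energy2}, $|y|\le\sqrt2\,d$ on $[0,t_1]$, so the required bound holds on this interval. For $t\ge t_1$ with $y(t)\neq0$, \eqref{sandwich} and \eqref{extinction} give
\[c\left(|y(t)|+\|U(y(t))\|\right)\le e^{-1/\cV(y(t))}\le e^{-1/\cV(y(t_1))}\le(\sqrt2\,d)^\theta .\]
For $d_0$ small, \eqref{sandwich} also gives $\cV(y(t_1))\le C/\log(1/d)$. Hence $y$ vanishes after the time $4d^2/\kappa^2+C/\log(1/d)$, which proves (ii). Letting $d\to0$, we see that $y_0=0$ implies $y\equiv0$.

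\emph{Proof of (iii).} If $d_0\le\kappa$, we can take $t_1=0$, so every solution is strong. Let $y$ and $\tilde y$ be two solutions which agree on $[0,t_*]$. If $y(t_*)=0$, both vanish afterwards by \eqref{extinction}. Otherwise $U$ is Lipschitz near $y(t_*)$, and on some interval $[t_*,t_*+\ell]$ we have
\[\tfrac d{dt}|y-\tilde y|^2\le C\left(1+|\nabla y|^4\right)|y-\tilde y|^2 .\]
By Gronwall's lemma, the two solutions agree on this interval too. Hence $y=\tilde y$. \hfill$\Box$

\section*{Conclusion}
A localized force of fixed direction, given by a continuous function of the current velocity alone, stabilizes a three-dimensional viscous fluid at rest in small time, although the linearized system may be uncontrollable. The same law stops all Leray--Hopf solutions in finite time. We have not treated nonzero steady states, the limiting exponent $\theta=1/2$, or the existence of a settling time which is uniform for large data.

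\appendices
\section{Auxiliary inequalities}

\begin{lemma}\label{lem-W}
Assume (H2) and let $W$ be given by \eqref{defW}. For all sufficiently large $s$ and all $\psi\in D(A)$,
\[s^2\ip{W\psi}{\psi}\le8\ip{AW\psi}{\psi}+|J^*\psi|^2+|R^*\psi|^2 .\]
\end{lemma}

\noindent\textbf{Proof.} Let $N(\psi)^2=|J^*\psi|^2+|R^*\psi|^2$. Write $\psi=\psi^\flat+\psi^\sharp$, with $\psi^\flat\in E_s$ and $\psi^\sharp\perp E_s$. Since $W=I$ on $E_s^\perp$, we have $|\psi^\sharp|^2\le\ip{W\psi}{\psi}$.

The modes with eigenvalue larger than $s^2/4$ contribute at most $4s^{-2}\ip{AW\psi}{\psi}$ to $\ip{W\psi}{\psi}$. On the other modes $W\le e^{2K-Ks}$, because $h(t)\ge t-1$. By (H2), they contribute at most
\[e^{2K-Ks}|\psi^\flat|^2\le e^{2K-s}N(\psi^\flat)^2\le Ce^{-s}\left(N(\psi)^2+\ip{W\psi}{\psi}\right).\]
The lemma follows as soon as $Ce^{-s}\le1/(2s^2)\le1/2$. \hfill$\Box$

The next lemma concerns the Stokes operator. It is a consequence of an interpolation inequality of Chaves-Silva, Ferreira-Silva and Souza \cite{CFS}, whose proof follows the method of Chaves-Silva and Lebeau \cite{CSL}.

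\begin{lemma}\label{lem-spec}
Let $O\subset\Omega$ be a nonempty open set. There exists $C>0$ such that
\[|\psi|\le e^{Cs}\left(\|\Delta\psi_1\|_{L^2(O)}+\|\Delta\psi_3\|_{L^2(O)}\right),\quad\forall s\ge1,\ \forall\psi\in E_s .\]
\end{lemma}

\noindent\textbf{Proof.} For $\psi=\sum_{\mu_j\le s^2}a_jw_j$, let
\[u(t)=\sum_{\mu_j\le s^2}a_j\frac{\sinh(t\sqrt{\mu_j})}{\sqrt{\mu_j}}\,w_j,\qquad v=(\Delta u_1,\Delta u_3).\]
Let $\mathcal Z=(0,1)\times\Omega$ and $\mathcal W=(1/4,3/4)\times\Omega$. After exchanging the coordinates $x_2$ and $x_3$, \cite[Theorem 1.6]{CFS} states the following. There exist $\beta_0,s_1,k_1,k_2>0$ and $\nu\in(0,1)$ such that, for every $\beta\in(0,\beta_0]$, there is $C_\beta$ with
\[\|v\|_{H^1(\mathcal W)}\le C_\beta\left(e^{-k_1s/\beta}\|v\|_{H^1(\mathcal Z)}+e^{k_2s/\beta}\|v\|_{H^1(\mathcal Z)}^{1-\nu}\|\partial_tv(0)\|_{L^2(O)}^\nu\right)\]
for all $s\ge s_1$ and all $\psi\in E_s$.

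By the regularity of the Stokes problem, $\|v\|_{H^1(\mathcal Z)}\le Ce^{2s}|\psi|$. Since $u(t)\in V$, Poincar\'e's inequality in the direction $x_2$ gives
\[|u_2|\le C|\partial_2u_2|=C|\partial_1u_1+\partial_3u_3| .\]
Also $\|u_k\|_{H^1}\le C|\Delta u_k|$ for $k=1,3$. Hence $t|\psi|\le|u(t)|\le C|v(t)|$, and so $|\psi|\le C\|v\|_{H^1(\mathcal W)}$.

Fix $\beta\le\min\{\beta_0,k_1/3\}$. For $s$ large, the first term of the interpolation inequality can be absorbed. Since $\partial_tv(0)=(\Delta\psi_1,\Delta\psi_3)$, this proves the lemma for large $s$. The remaining values follow because $E_s$ increases with $s$. \hfill$\Box$

The last lemma is the propagation of smallness for analytic functions. It is due to Vessella \cite{V}; see also \cite{AEWZ}.

\begin{lemma}\label{lem-prop}
Let $r>0$, $C_1>0$, and let $O'\subset\Ball(0,r/2)$ be a ball. There exist $C>0$ and $\vartheta\in(0,1)$ with the following property. If $M_1>0$ and $g$ satisfies $|\partial^\alpha g|\le M_1C_1^{|\alpha|}|\alpha|!$ on $\Ball(0,2r)$ for all $\alpha\in\mathbb N^3$, then
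\[\|g\|_{L^\infty(\Ball(0,r))}\le C\|g\|_{L^2(O')}^\vartheta M_1^{1-\vartheta}.\]
\end{lemma}

\end{document}
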